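\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\sC}{\mathsf C}
\newcommand{\sG}{\mathsf G}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\bh}{\mathbf h}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Codimension Five Regularity for Yang Mills Limits]{Codimension Five Regularity for Yang Mills Limits\\ of Density Less Than Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

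\begin{abstract}
Consider smooth $SU(k)$ Yang-Mills connections of bounded energy on a domain in $\R^n$, converging to a connection $A$ and a defect measure $\nu$. Tian's conjecture predicts that the singularities of the limit have codimension at least five. We prove this, in every dimension, on the open set where the energy density is less than that of two instantons. Outside a relatively closed subset of dimension at most $n-5$, the connection $A$ extends smoothly and $\nu$ is locally either zero or the area measure of a smooth minimal submanifold. The bound is sharp. We assume no stability, no first order equation, and no stationarity of $A$. The main new estimate is a one-sided second order refinement of the energy identity. It gives a frequency bound, and hence unique continuation, for the size of the bubbles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A_i$ be smooth Yang-Mills connections on $SU(k)$-bundles over a ball in $\R^n$, $n\ge5$, with uniformly bounded energy. Put $m=n-4$, and normalize norms so that an instanton of charge one on $\R^4$ has energy one. By \cite{Uh,Na,Ti} a subsequence converges up to gauge, smoothly off a closed set of locally finite $\cH^m$ measure, to a connection $A$, and
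\[
|F_{A_i}|^2dx\to\mu=|F_A|^2dx+\nu .
\]
The defect measure $\nu$ is $m$-rectifiable \cite{Ti}. Naber and Valtorta \cite{NV} proved the energy identity: its density is almost everywhere a finite sum of energies of Yang-Mills connections on $S^4$. The density
\[
\Theta(x)=\lim_{r\to0}\frac{\mu(B_r(x))}{\omega_mr^m}
\]
exists at every point and is upper semicontinuous.

These results describe the limit at almost every point, but not in a neighborhood of such a point. That is the question we study.

\begin{definition}
A point is \emph{regular} if, in some neighborhood of it, $A$ extends smoothly after a gauge transformation and $\nu$ is either zero or a constant multiple of the area measure of a smooth minimal $m$-dimensional submanifold. The closed set of all other points is denoted by $\Sing(A,\nu)$.
\end{definition}

Tian \cite{Ti} conjectured that singular sets of stationary connections have codimension at least five, and expected the same of limits of smooth connections. For a stationary admissible connection, Tao and Tian \cite{TT} showed that the singular set is $\cH^m$-null. To our knowledge no smaller bound has been published for general Yang-Mills connections. For limits even this much is unclear, because $A$ alone is not known to satisfy the monotonicity formula; compare \cite{HLW}. The corresponding conjecture for harmonic maps was recently disproved \cite{JLY}.

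The difficulty lies at points where $\mu$ is asymptotic to a plane. Near such a point $A$ resembles a family of instantons whose scale tends to zero. Nothing in the energy identity prevents the scale from vanishing on a fat Cantor set, or on one side of a hypersurface. Excluding this is a unique continuation problem.

\subsection{Main Results for Weak Limits of Yang Mills}

\begin{theorem}[Codimension Five Regularity]\label{t:main}
Let $(A,\nu)$ be a limit of smooth $SU(k)$ Yang-Mills connections of bounded energy on a ball in $\R^n$. Then
\[
\dim_{\cH}\big(\Sing(A,\nu)\cap\{\Theta<2\}\big)\le n-5 .
\]
\end{theorem}

In particular, in the open set $\{\Theta<2\}$ the connection $A$ extends smoothly across $\nu$-almost every point, and the blow up locus is a smooth minimal submanifold away from a set of dimension $n-5$.

\begin{corollary}\label{c:sphere}
If the $A_i$ live on the round sphere $S^n$ and their energies converge to a number less than $2\operatorname{Vol}(S^{n-4})$, then $\dim_{\cH}\Sing(A,\nu)\le n-5$.
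\end{corollary}

\begin{remark}
The bound is sharp for $k\ge4$. The $SO(5)$-invariant soliton on $\R^5$, see \cite{BT}, taken in the spin representation, blows down to the cone over the spin connection of $S^4$. This cone has density one. Now take products with $\R^{n-5}$.
\end{remark}

\begin{remark}
We do not prove the full conjecture. Points with $\Theta\ge2$, where several bubbles or nonminimal bubbles can interact, are left open. We also do not treat general Riemannian metrics.
\end{remark}

\subsection{Outline of Proofs and Techniques}

Near a planar point write $x=(y,z)\in\R^m\times\R^4$. Integration in $z$ produces a second moment $f$, an excess $p$, and a tensor $G$ with trace $K$. In the model case the slices are instantons, described by a harmonic map $\phi(y)$ into the framed moduli space, which is a cone. Then $f=|\phi|^2$, $G=\nabla\phi\otimes\nabla\phi$ and $2p=K$. In general, stationarity gives
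\[
\Delta f\approx2K,\qquad \nabla p\approx\dv G .
\]
These would imply monotonicity of Almgren's frequency \cite{Al} if $W=2p-K$ vanished. We cannot show that $W$ is small, since a definite part of the excess may sit on slices far from any instanton. However, an upper bound for its integral is enough. If the total excess is $E$, then Theorem \ref{t:signed} gives roughly
\[
\int\varphi\,W\le CE\,|\log E|^{-1-\gamma}\qquad(\varphi\ge0).
\]
An exponent larger than one is what keeps the frequency bounded.

To prove this we use a form of Hopf's maximal lemma \cite{Ho} to restrict to points where the heat potentials of $W$ are nonnegative. At such points a Weiss type formula \cite{We} yields a dichotomy. Either a reverse H\"older inequality holds on many scales, and Gehring's argument \cite{Ge} shows that these points carry little excess. Or the slice is very close to a single smooth instanton, and a Bochner formula shows that $W$ is small there.

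A second difficulty is that the bubbles sit in a background field, on a curved submanifold, and may be far smaller than both. Section \ref{s:neck} proves sharp decay in the neck, which lets us cut off the background. Sections \ref{s:curved} and \ref{s:center} deal with the curvature by means of a center manifold.

The overall scheme is Almgren's, in the form given by De Lellis and Spadaro \cite{DS}. Approximation by minimal graphs appears in \cite{BDF}. Three ideas are taken from the recent work \cite{OA1} on stationary integral varifolds, see also \cite{OA2}: replacing minimality by a signed excess estimate, selecting points with heat potentials, and using unique continuation at the stopping scale. The signed estimate there rests on counting sheets with integer multiplicity and does not apply to diffuse bubbles. We use none of the results of these papers.

\section{Preliminaries}

Constants $C$ and $c$ depend on $n$, $k$ and on constants already fixed. We write $\sC_r=B_r^m\times B_r^4$. A star, as in $\sC_r^*$ or $B_r^*$, denotes enlargement by a fixed factor, which may grow from one statement to the next. Sums over radii are dyadic. Until Section \ref{s:proof}, $A$ denotes a smooth Yang-Mills connection with curvature $F$.

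\subsection{Known Results}
Put $\theta(x,r)=\omega_m^{-1}r^{-m}\int_{B_r(x)}|F|^2$. Let $r_A(x)$ be the largest $r$ with $|F|\le r^{-2}$ on $B_r(x)$. This is a $1$-Lipschitz function.

\begin{enumerate}
\item[(K1)] $\theta$ is nondecreasing in $r$ \cite{Pr}. If $\theta(x,2r)<\ep_{n,k}$, then $r_A(x)\ge r$ \cite{Uh,Na}. When $\theta\le2$, a Vitali covering therefore gives
\begin{equation}\label{e:mink}
|\{r_A\le t\}\cap B_\rho|\le Ct^4\rho^m\qquad(t\le\rho).
\end{equation}
\item[(K2)] Tangent measures of a limit are again limits, and are cones. A cone is invariant under the span of its points of maximal density. If $\iota_eF_{A_i}\to0$ in $L^2_{loc}$ for all $e\in\R^m$, then the limit is invariant under $\R^m$ and its connection is smooth \cite{Ti}.
\item[(K3)] A finite energy Yang-Mills connection on $\R^4$ with $F^+\not\equiv0$ has $\int|F^+|^2\ge1$, and likewise for $F^-$. This is \cite[Theorem 1.1]{GKS} for $SU(k)\subset SO(2k)$. So a solution of energy less than $2$ is flat or is an instanton of charge $\pm1$.
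\item[(K4)] The density of $\nu$ is almost everywhere a finite sum of energies of such solutions \cite{NV}.
\item[(K5)] A stationary connection of small scale invariant energy, smooth off a closed set of finite $\cH^m$ measure, extends smoothly on a smaller ball after a gauge transformation \cite{TT}.
\end{enumerate}

\begin{lemma}\label{l:product}
Let $A_j$ be defined on domains exhausting $\R^n$, with $\theta\le3/2$ and $\iota_eF_{A_j}\to0$ in $L^2_{loc}$ for all $e\in\R^m$. Then, along a subsequence, either $A_j$ converges smoothly to a flat connection or to the pullback of an instanton of charge $\pm1$, or the energy converges to $\cH^m$ on one translate of $\R^m$.
\end{lemma}
\begin{proof}
By (K2) the limit is the product of $\R^m$ with a measure on $\R^4$ of mass at most $3/2$. By (K3) and (K4), its diffuse part has mass $0$ or $1$ and each atom has mass $1$.
\end{proof}

\subsection{Splitting the Curvature}
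Orient $\R^4$ and write $F=F^-+F^++b+F_{yy}$. Here $F^\pm$ are the two parts of the vertical curvature and $b$ is the mixed part. Put
\[
u=(F^+,F_{yy}),\qquad w=(b,u),\qquad \xi=2|F^+|^2+|b|^2+|F_{yy}|^2 .
\]
The closed Chern-Weil form $Q$ satisfies $Q\wedge dy=(|F|^2-\xi)\,dx$. The stress tensor $T_{\alpha\beta}=|F|^2\delta_{\alpha\beta}-2\langle\iota_\alpha F,\iota_\beta F\rangle$ is divergence free. Its horizontal block is $|F|^2I-\sG$ with $\sG\ge0$. Its vertical block has trace $\tr\sG=2|b|^2+4|F_{yy}|^2$. The vertical and mixed blocks are $O(|w||F|)$.

For a cutoff $\chi(z)$ write $[g](y)=\int\chi g\,dz$, and define
\begin{equation}\label{e:dens}
p=[\xi],\quad G=[\sG],\quad K=\tr G,\quad f=[2|\iota_zF|^2],\quad V_i=[T(z,e_i)].
\end{equation}
Then $W=2p-K=[4|F^+|^2-2|F_{yy}|^2]$. We have $f=[|z|^2|F|^2]+O([|z|^2|w||F|])$, $K\le4p$, and
\begin{equation}\label{e:cs}
(V\cdot e)^2\le f\,G(e,e).
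\end{equation}
Let $Y(y)$ be horizontal. Testing $T$ with $\chi\varphi(y)z$, $\chi|z|^2Y$ and $\chi Y$ gives
\begin{align}
\dv V&=K+O\big(\textstyle\int|z||\nabla\chi||w||F|\,dz\big),\label{e:outer}\\
\nabla f&=2V+\dv O\big([|z|^2|w||F|]\big)+O\big(\textstyle\int|z|^2|\nabla\chi||w||F|\,dz\big),\label{e:moment}\\
\nabla p&=\dv G+O\big(\textstyle\int|\nabla\chi|\,\xi\,dz\big).\label{e:inner}
\end{align}
For \eqref{e:inner} we subtracted $\int Q\wedge d(\chi\,\iota_Ydy)=0$. The difference is the variation of $\int\xi$. The term containing $d\chi$ pairs $w$ with $d\chi\wedge\iota_YF$, so it is $O(|\nabla\chi||Y|\xi)$.

Let $\delta_A=(d_A^*,\sqrt2d_A^+)$ be the deformation operator of a slice. The Weitzenb\"ock formula for $F$ splits as
\begin{equation}\label{e:weitz}
\nabla^*\nabla u=w*w,\qquad \nabla_y^*\nabla_yb+\delta_A^*\delta_Ab=u*b .
\end{equation}
In particular $\nabla^*\nabla w=F*w$ and $-\Delta|u|\le C\xi$.

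The field $w$ also solves a first order system $\mathcal Dw=0$ in which $F^-$ does not appear. It consists of the $yyy$ and $yyz$ Bianchi identities, the self-dual part of the $yzz$ identity, and the Yang-Mills equations. In the last of these, $d_z^*F^-$ is replaced by $d_z^*F^+$ using the $zzz$ identity.

The symbol of $\mathcal D$ at $(\eta,\kappa)\ne0$ is injective. If $\eta\neq0$, the $yyz$ equation gives $\kappa\wedge b_i=\eta_i\omega$ for a single vertical form $\omega$. Then $\omega+b+F_{yy}$ is killed by both wedge and contraction with $(\eta,\kappa)$, so it vanishes. If $\eta=0$, use the ellipticity of $\delta_A$.

Hence $w$ satisfies interior estimates at the scale $r_A$. Both $w$ and $F$ satisfy a refined Kato inequality, see \cite{CGH}. So there is $q\in(0,1)$ with
\begin{equation}\label{e:kato}
-\Delta|F|^q\le C|F|^{1+q},\qquad -\Delta|w|^q\le C|F||w|^q .
\end{equation}

\subsection{Sheets}
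Fix a small $\ep_0$ and define the \emph{core} $\cK=\{|F|\ge\ep_0r_A^{-2}\}$. The closed ball $\overline B_{r_A(x)}(x)$ contains a point where $|F|=r_A(x)^{-2}$. Either that point is in $\cK$, or $r_A\le\sqrt{\ep_0}\,r_A(x)$ there. Iterating gives $d(x,\cK)\le2r_A(x)$. Thus $|F|\le4\ep_0\,d(\cdot,\cK)^{-2}$ off $\cK$.

Suppose $\rho^2|F|\le\omega\le C\ep_0$ on the boundary of a four dimensional disc of radius $\rho$. Then the integral of $Q$ over the disc is within $C\omega^2$ of an integer, its \emph{charge}. The charge is unchanged when the disc is deformed through such discs.

\begin{definition}
Let $S$ be an $m$-dimensional graph of small slope, and let $d$ be the distance to $S$. We call $A$ a \emph{sheet of height $h$} over $S$ in a region if $\theta\le1+\ep_0$ on all balls there, $\cK\subset\{d\le h\}$, and the normal discs of radius at least $2h$ have charge one.
\end{definition}

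\begin{lemma}\label{l:sheet}
In the interior of the region a sheet of height $h$ has the following properties.
\begin{enumerate}
\item $d^2|F|\le C\ep_0$ for $d\ge2h$. Also $r_A\le C(d+h)$, and each point of $S$ is within $Ch$ of $\cK$.
\item If $S=\R^m$, the region is $\sC_1^*$ and $h\le\ep_0$, then $\int_{\sC_1}\xi\le C\ep_0$.
\item In the same situation let $x'\in\cK\cap\sC_1$ have $|z'|\ge\tau h$. Put $\Gamma_t=t^{-m/2}e^{-|x-x'|^2/4t}$. Then for $h^2\le t\le1$,
\[
\int|z|^2|F|^2\,\Gamma_t\ge c(\tau)h^2-Ce^{-c/t}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
A normal disc of radius $2h$ has energy at least $1/2$, so it contains a point with $|F|\ge ch^{-2}$. This gives (1).

For (2), the energy of $B_1^m\times B^4_{2\ep_0}$ is at most $\omega_m(1+C\ep_0)$ by the density bound. The integral of $Q\wedge dy$ over this set is at least $\omega_m(1-C\ep_0)$. The rest of $\sC_1$ has energy at most $C\ep_0^2|\log\ep_0|$.

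For (3), we have $\theta(x',\tau h/2)\ge c(\tau)$. This follows from (K1) if $r_A(x')\le\tau h/8$, and otherwise from $|F(x')|\ge ch^{-2}$ and interior estimates. Now $T:\nabla^2\Gamma_t\le|F|^2\partial_t\Gamma_t$ and $\dv\dv(|z|^2T)=2\tr\sG\ge0$. So the integral is nondecreasing in $t$, up to the error from a cutoff.
\end{proof}

\begin{lemma}\label{l:charge}
If the energy of $A_j$ converges on $\R^n$ to $\cH^m$ on $\R^m$, then on each fixed ball $A_j$ is, for one orientation of $\R^4$, a sheet of height $o(1)$.
\end{lemma}
\begin{proof}
Only the charge needs proof. By \eqref{e:outer} and \eqref{e:cs}, $\int K_j\to0$. Choose a slice at which the maximal function of $K_j$ tends to zero. Let $x_j$ minimize $r_{A_j}$ on it, with value $r_j\to0$. Apply Lemma \ref{l:product} to the rescalings at $x_j$. At the scale $r_j$ the limit is an instanton of charge $\pm1$. At any scales $s_j\gg r_j$ it is the plane through $x_j$. So all the discs centered at $x_j$ of radius between $Cr_j$ and $1$ have the same charge, $\pm1$.
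\end{proof}

\section{Neck Estimates}\label{s:neck}

This section contains two decay estimates away from the core. The first is rough, and the second identifies the correct powers. Here $J$ is a large exponent, which is fixed in Section \ref{s:curved}. The submanifold $\Sigma$ is a graph of small slope with $C^{10}$ norm at most one.

\begin{theorem}\label{t:rough}
Let $h$ be constant, or let $h=C\ell^J$ for a small function $\ell$ on $\Sigma$ with $|\nabla\ell|+\ell|\nabla^2\ell|\le C$. If $d^2|F|\le C\ep_0$ for $d\ge h$ in $B_1^*$, then for some $\alpha>0$,
\begin{equation}\label{e:rough}
|F|\le C\ep_0\big((h/d)^\alpha d^{-2}+1\big)\qquad\text{on }B_1\cap\{d\ge h\}.
\end{equation}
\end{theorem}

For the second estimate fix a radius $r\ge h$. Let $\|v\|_\rho$ be the supremum, over base balls $B_r(y)$ in the smaller region, of the $L^2$ mean of $v$ over $B_r(y)\times\{d\sim\rho\}$. Let $\sP$ be the supremum, over such balls in the larger region, of $r^{-m}\int_{B_r(y)\times\{d\le Ch\}}\xi$. When $r\le\rho$, interior estimates turn bounds on $\|\cdot\|_\rho$ into pointwise bounds.

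\begin{theorem}\label{t:neck}
Let $A$ be a sheet of constant height $h$.
\begin{enumerate}
\item Suppose the sheet lies over $\R^m$ in $\sC_1^*$, with $|F|\le\eta d^{-5}$ for $d\ge2h$. Then for $2h\le\rho\le1$,
\[
\rho^2\|F\|_\rho\le C\big((h/\rho)^{1.98}+\sqrt{\sP}\,(h/\rho)^{0.99}+\eta\rho^{1.98}\big).
\]
\item Suppose the sheet lies over $\Sigma$ in $B_\ell^*$ and satisfies \eqref{e:rough}. Assume $h\le C\ell^J$ and $\ell L^3\le1$, where $L=|\log h|$. Split $F$ using the normal spaces of $\Sigma$. Then for $2h\le\rho\le\ell$,
\begin{align}
\|w\|_\rho&\le C\big((h\sqrt{\sP}+Lh^2)\rho^{-3}+1\big),\label{e:wneck}\\
\|F\|_\rho&\le C\big(h^2\rho^{-4}+h\sqrt{\sP}\rho^{-3}+|\log\rho|\big).\label{e:Fneck}
\end{align}
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{t:rough}}
For $0<\beta<2$ and small $d$ we have $-\Delta d^{-\beta}\ge c\,d^{-\beta-2}$. Let $\zeta(y)\ge0$ vanish on a smaller ball and equal one near the lateral boundary. Consider
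\[
\Psi=h^{1-q}d^{-1-q}+Md^{-q/2}+\zeta d^{-2q}.
\]
If $M$ is large, then $-\Delta\Psi\ge cd^{-2}\Psi$ for small $d$. Indeed, derivatives of $\zeta$ are absorbed by the middle term. Derivatives of $h$ are absorbed by the first term where $d\le c\ell$, and by the middle term elsewhere, since $J$ is large. By \eqref{e:kato} and the maximum principle, $|F|^q\le C\ep_0^q\Psi$. This is \eqref{e:rough} with $d^{-1/2}$ in place of $1$.

With this bound on the potential $|F|$, the same function with middle term $M(2-d^{1-q})$ is a strict supersolution of $-\Delta-C|F|$. A second comparison on a smaller ball proves \eqref{e:rough}. \qed

\subsection{Proof of Theorem \ref{t:neck}}
In case (2) rescale $\ell$ to one. Then the geometry of $\Sigma$ is bounded by $\kappa=C\ell$, and $|F|\le\eta d^{-5}$ with $\eta=C\ell^2$. In case (1) put $\kappa=0$.

The shell $\{d\sim1\}$ is simply connected and has small curvature, so it has a gauge with $|A|\le C\sup|F|$. Extend this gauge inward by parallel transport along normal rays. By \eqref{e:rough} we get $d|A|\le\ep(d)$. In case (1), $\ep\le C\ep_0$. In case (2) we may take $\ep(d)=C\ep_0(h/d)^\alpha+C\kappa$, so that $\sum_\rho\ep(\rho)$ is small.

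We have $|\mathcal Dw|\le C\kappa|F|$. In normal coordinates $\mathcal D$ differs from a constant coefficient operator by $O(\kappa)\nabla+O(\kappa+|A|)$. That operator has a left inverse with kernel $O(|x|^{1-n})$, whose integral in $y$ is $O(|z|^{-3})$. Apply the inverse to $w$, cut off at $d\sim h$ and at $d\sim1$ and multiplied by $\zeta^{20}$, where $\zeta(y)$ is a lateral cutoff. Include the weight $\zeta^{20}$ in the norms. Young's inequality and interior estimates give
\[
\|w\|_\rho\le C\frac{h\sqrt{\sP}}{\rho^3}+C\eta+C\sum_\sigma\min\Big(1,\frac\sigma\rho\Big)^3\big(\ep(\sigma)\|w\|_\sigma+\kappa\sigma\|F\|_\sigma\big).
\]
The lateral cutoff was treated as follows. Where $\zeta\le\sqrt d$, or where $d\ge c$, the bound $|F|\le\eta d^{-5}$ gives a contribution $C\eta$. Elsewhere the cutoff adds $C\sqrt d$ to $\ep(d)$, which does no harm.

For $F^-$ consider the vertical one-form $\beta=\iota_zF^-$ on a slice, so that $|\beta|=|z||F^-|/\sqrt2$. Cartan's formula and $d_zF^-=-d_zF^+$ give $|\delta_A\beta|\le C|z||\nabla w|$. Apply the four dimensional left inverse. On the shell $|z|\sim\rho$, the contribution of sources with $|z'|\ge8\rho$ is a constant form, up to a remainder with kernel $C\rho|z'|^{-4}$. Since $\beta(z)=0$, that constant form is bounded by the remaining terms. Therefore
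\[
\|F^-\|_\rho\le C\frac{h^2}{\rho^4}+C\eta+C\sum_\sigma\min\Big(1,\frac\sigma\rho\Big)^4\big(\ep(\sigma)\|F^-\|_\sigma+\|w\|_\sigma+\kappa\sigma\|F\|_\sigma\big).
\]

In case (1) the terms with $\ep$ are absorbed at the cost of $0.01$ in the exponents, first for $w$ and then for $F^-$. In case (2) they are absorbed without loss.

It remains to close the estimates in case (2). Return to the original scale and let $\Lambda$ be the best constant in \eqref{e:Fneck}. The first inequality gives \eqref{e:wneck} with the additional term $C\Lambda(Lh^2\rho^{-3}+\ell h\sqrt{\sP}\rho^{-3}+\ell L)$. The second then gives $\Lambda\le C+C\ell L^2\Lambda$. Hence $\Lambda\le C$. \qed

\section{Excess Estimates on Flat Sheets}

We now control $u$ by the rest of the curvature, and deduce decay on many scales. Put $E=\int_{\sC_1^*}\xi$ and $E_1=\|w\|^2_{L^1(\sC_1^*)}$.

\begin{lemma}\label{l:good}
Assume $\theta\le2$ on $\sC_1^*$, and let $\mathcal M(x)=\sup_\rho\rho^{-m}\int_{B_\rho(x)\cap\sC_1^*}\xi$. For $0<\lambda\le1$,
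\[
\int_{\sC_1\cap\{\mathcal M\le\lambda\}}|u|^2\le C\lambda^cE+CE_1 .
\]
\end{lemma}
\begin{proof}
Put $r=\min(r_A,1)$, $v=|w|^q$ and $s=2/q>2$. By \eqref{e:kato},
\[
v(x)\le C\int|x-x'|^{2-n}|F|v\,dx'+CE_1^{q/2}.
\]
Split the operator according to $|x-x'|\sim\rho$, $r(x)\sim2^{-i}\rho$ and $r(x')\sim2^{-j}\rho$. For fixed $i,j$, the pieces with different $\rho$ have disjoint domains and disjoint ranges. When $\rho\ge r(x)/2$, H\"older's inequality and \eqref{e:mink} bound the norm on $L^s$ by $C2^{-4i/s}2^{-(2-4/s)j}$. Otherwise $i\approx j<0$ and the norm is at most $C2^{2j}$.

Given a small $\tau$, let $\mathcal N$ consist of those $x$ with $r(x)\le\tau$ such that $r^2|F|\le\tau$ at every $x'\in B_{r(x)/\tau}(x)$ with $r(x')\ge\tau r(x)/4$. On $\mathcal N$ the pieces with $2^i,2^j\le c/\tau$ gain a factor $\tau$. The other pieces sum to $C\tau^c$. Hence
\[
\int_{\mathcal N\cap\sC_1}|w|^2\le C\tau^cE+CE_1 .
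\]

If $x\notin\mathcal N$ and $r(x)\le\tau$, interior estimates give a nearby ball with energy at least $\tau^Cr(x)^m$, on which $r$ is comparable to $r(x)$ up to powers of $\tau$. By Fubini's theorem and $\theta\le2$,
\[
\int_{(B_\rho\cap\{r\le C\rho\})\setminus\mathcal N}r^{-4}\le C\tau^{-C}\rho^m .
\]
Define $\mathcal M'\le\mathcal M$ using only radii at least $r(x)/2$. A Vitali covering gives $\int_{\{\mathcal M'>t\}\setminus\mathcal N}r^{-4}\le C\tau^{-C}E/t$. From $-\Delta|u|\le C\xi$ and interior estimates we have $|u|\le Cr^{-2}\mathcal M'+C\sqrt{E_1}$. So the integral of $|u|^2$ over $\{\mathcal M\le\lambda\}\setminus\mathcal N$ is at most $C\tau^{-C}\lambda E+CE_1$. Take $\tau$ to be a small power of $\lambda$.
\end{proof}

\begin{lemma}\label{l:pK}
For a sheet of height at most $\ep_0$ over $\R^m$ in $\sC_1^*$,
\[
\int_{\sC_1}\xi\le C\int_{\sC_1^*}\tr\sG+CE^{1+c}+CE_1 .
\]
\end{lemma}
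\begin{proof}
Use a cutoff at $|z|\sim1$. The error in \eqref{e:inner} is at most $CE_1$. Put $\kappa=\int K+E_1$. By \eqref{e:inner}, $p$ is locally the sum of a Calder\'on-Zygmund transform of $G$, a potential of the error, and a harmonic function with gradient $O(\kappa)$. So there is a constant $\bar p$ such that $|\{|p-\bar p|>t\}|\le C\kappa/t$, and such that $\int\varphi(p-\bar p)=O(\kappa)$ for smooth $\varphi$.

Outside a small set of $y$ we have $\mathcal M\le CE$ on the whole slice. By Lemma \ref{l:good}, $p\le K+2[|u|^2]\le C\kappa+CE^{1+c}$ on most slices. This bounds $\bar p$, and the lemma follows.
\end{proof}

For a sheet over $\R^m$ in $\sC_1^*$, and after any choice of origin, put
\begin{equation}\label{e:beta}
\begin{gathered}
h(r)=\sup\{|z|:(y,z)\in\cK,\ |y|\le r\},\qquad \beta(r)=\frac{h(r)}r,\\
\bar\beta(r)=r+\sup_{r\le r'\le1}\frac{r}{r'}\beta(r').
\end{gathered}
\end{equation}
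Note that $\bar\beta(Mr)\le M\bar\beta(r)$ for $M\ge1$.

\begin{theorem}\label{t:decay}
There is $\delta_2>0$ such that if $\beta\le\delta_2$ at all radii larger than $r$, then
\[
d^2|F|\le C\big(r\bar\beta(r)/d\big)^{3/2}\ \text{ on }\sC_r\cap\{d\ge Cr\bar\beta(r)\},\qquad r^{-m}\int_{\sC_r}\xi\le C\bar\beta(r)^{3/2}.
\]
\end{theorem}
\begin{proof}
First consider a sheet of height $h$ in $\sC_1^*$ with $|F|\le\eta d^{-5}$ for $d\ge2h$ and with $E\le\eta$. Let $P(\rho)$ be the scale invariant excess of a cylinder of radius $\rho$. Theorem \ref{t:neck}(1), with $\sP\le C$, gives $d^2|F|\le C(h/d)^{0.99}+C\eta d^{1.98}$. By \eqref{e:outer} and \eqref{e:cs},
\[
\int_{\sC_\rho}\tr\sG\le C\rho^{-2}\int_{\sC_{2\rho}}|z|^2|F|^2 .
\]
Lemma \ref{l:pK} now gives
\[
P(\rho)\le C(h/\rho)^{1.98}+C\eta^2\rho^{3.96}+CP(M\rho)^{1+c}
\]
for a fixed $M$. We have $P\le C\ep_0$ for $\rho\ge Ch$. So the last term is at most $M^{-10}P(M\rho)$, and iteration gives $P(\rho)\le C(h/\rho)^{1.98}+C\eta\rho^{3.96}$.

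Apply Theorem \ref{t:neck}(1) again, now with $r=\rho$. It gives $d^2|F|\le C(h/d)^{3/2}+C\eta d^{1.9}$.

Let $\eta(r)$ be the least number which bounds both $P(r)$ and $(d/r)^{3/2}d^2|F|$ in the neck of $\sC_r$. We have shown that $\eta(\tau r)\le C_\tau\beta(Mr)^{3/2}+C\tau^{1.9}\eta(r)$. Fix $\tau$ with $C\tau^{1.9}\le\frac12\tau^{3/2}$ and iterate.
\end{proof}

We record one consequence of such decay. Suppose $d^2|F|\le C(h/d)^{3/2}$ for $d\ge2h$ on a slice of a sheet. The slice has energy at most $2+p$ inside $\{d\le2h\}$. Splitting the integral at $d=hp^{-1/3}$ when $p$ is small gives
\begin{equation}\label{e:holder}
[|z|^2|F|^2]\le Ch^2(1+p),\qquad [|z|^2|w||F|]\le Ch^2(p^{1/3}+p).
\end{equation}

\section{The Signed Excess Estimate}

The following is the main estimate of the paper. We use a fixed cutoff at $|z|\sim1$, extend $p$ and $W$ by zero outside $B_4^m$, and write $\sM p$ for the centered maximal function.

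\begin{theorem}[Signed Excess]\label{t:signed}
There are $\delta,\gamma>0$ with the following property. Let $A$ be a sheet of height $\delta$ over $\R^m$ in $\sC_1^*$, with $\int_{\sC_1^*}\xi\le E\le\delta$. If $\varphi\ge0$ is supported in $B_1^m$ and $\|\varphi\|_{C^2}\le1$, then
\[
\int\varphi W\le C|\log E|^{-1-\gamma}\int_{\{\sM p>\sqrt E\}}p+CE^{1+\gamma}+CE_1 .
\]
\end{theorem}

In the proof put
\[
L=|\log E|,\quad \lambda_0=E^{1/10m},\quad\lambda_1=\lambda_0^{1/2},\quad\lambda_2=\lambda_1^{1/4},\quad a=L^{-1+\gamma},\quad a_0=\ep_1a .
\]
The constants are chosen in the order $\ep_0\gg\delta_2\gg\delta_1$, and then $\ep_1,\gamma,\delta$.

\subsection{Selection of Points}
Write $W_t=e^{t\Delta}W$ and $S_t=\int_0^tW_s\,ds$. Put $t_*=E^{1/m}$ and
\[
U=\max_{0\le t\le t_*}(-S_t)\ge0 .
\]
This function is locally semiconvex in $B_2^m$. Where $U>0$, a maximizing time has $W_t\le0$, so $\Delta(-S_t)=W-W_t\ge W$. Hence $\Delta U\ge W\,1_{\{U>0\}}$ as measures. Since $\int U\le Ct_*E$,
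\begin{equation}\label{e:hopf}
\int\varphi W\le\int_{\{U=0\}}\varphi W+CE^{1+1/m}.
\end{equation}
By Lemma \ref{l:good}, the set $\{\sM p\le\lambda_2\}$ contributes at most $CE^{1+c}+CE_1$.

Fix a point with $\sM p>\lambda_2$. Move the origin to a point of this slice at which $r_A$ is smallest, and use the notation \eqref{e:beta}. Let $P(\rho)=\fint_{B_\rho}p$. Let $r_c$ be the largest radius with $\beta(r_c)\ge\delta_2$. It is positive by Lemma \ref{l:sheet}(1), because $A$ is smooth. For $\lambda\in[\lambda_0,\lambda_1]$ let $r_\lambda$ be the largest radius with $P(r_\lambda)=\lambda$. Then $r_\lambda\le CE^{0.9/m}$. We make two observations.

\smallskip
\noindent\emph{Tails.} Suppose $r\ge r_c$ and $P\le\lambda$ on $[r,1]$. Interior estimates give $|w|+d|\nabla w|\le C\sqrt\lambda\,d^{-2}$ over $B_r$ for $d\ge r$. So the part of $p$ coming from heights at least $Mr$ oscillates by at most $C\lambda/M$ on $B_r$. In particular, the part coming from heights at least $r$ is at most $C\lambda$ pointwise on $B_r$.

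\smallskip
\noindent\emph{Smooth cores.} Suppose $r\ge r_c$ and $\beta(r)\ge\delta_1$, and suppose the rescaled integral of $\tr\sG$ over a large cylinder $\sC_{Mr}$ is sufficiently small. Then the rescaled connection is smoothly close to an instanton of charge one, and $r_A\ge cr$ on the central slice. This follows from Lemma \ref{l:product}. In the remaining alternative the plane would pass through the origin, by our choice of origin, and $\cK$ would converge to it. That contradicts $\beta(r)\ge\delta_1$.

If in addition $P\le\lambda_1^{1/2}$ on $[r,1]$, interior estimates give $\sM p(0)\le C\lambda_1^{1/2}<\lambda_2$, which is excluded. In particular $r_c<r_{\lambda_1}$.

\smallskip
Call the point \emph{thin} if $\bar\beta(r_\lambda)^2\le\lambda/a_0$ for all $\lambda\in[\lambda_0,\lambda_1]$, and \emph{thick} otherwise.

\subsection{Thin Points}
At a thin point rescale $r_\lambda$ to one, and put $\mathsf s=\fint_{B_M}\sqrt p$ for a large fixed $M$. By interior estimates, the heights between $1$ and $M/2$ contribute at most $C_M\mathsf s^2$ to $p$ on $B_1$. By the observation on tails, larger heights contribute at most $C_M\mathsf s^2+C\lambda/M$.

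By \eqref{e:outer}, \eqref{e:holder} and Theorem \ref{t:decay}, the integral of $\tr\sG$ over $\sC_1^*$ is at most $C\bar\beta(C_M\mathsf s+\lambda)$. Lemma \ref{l:pK} then gives
\[
\lambda\le C_M(\bar\beta\mathsf s+\mathsf s^2)+\tfrac12\lambda .
\]
Hence $\mathsf s^2\ge ca\lambda$. The set $\{p>C\lambda/a\}$ accounts for at most half of $\mathsf s$. So by the Cauchy-Schwarz inequality, at the original scale,
\[
\int_{B_{Mr_\lambda}\cap\{p\le C\lambda/a\}}p\ \ge\ ca\lambda\,r_\lambda^m .
\]

Let $\Omega_\lambda$ be the union of the balls $B_{Mr_\lambda}$ over all thin points, and put $e(\lambda)=\int_{\Omega_\lambda}p$. These sets decrease as $\lambda$ increases. A Vitali covering and the maximality of $r_\lambda$ give
\[
e(\lambda)\le\frac Ca\int_{\Omega_\lambda\cap\{p\le C\lambda/a\}}p,\qquad|\Omega_\lambda|\le\frac{Ce(\lambda)}\lambda .
\]
With $\lambda'=a^{-3}\lambda$ it follows that $e(\lambda)\le Ca^{-1}(e(\lambda)-e(\lambda'))+Ca\,e(\lambda)$. Thus $e(\lambda')\le(1-ca)e(\lambda)$. We can take $cL/\log L$ such steps between $\lambda_0$ and $\lambda_1$, so
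\begin{equation}\label{e:thin}
\int_{\text{thin points}}p\le e(\lambda_1)\le e^{-cL^\gamma/\log L}\int_{\{\sM p>\sqrt E\}}p .
\end{equation}

\subsection{Thick Points}
Now let the point be thick for some $\lambda$, with $U=0$. Let $r_2$ maximize $\beta(r)/r$ on $[r_\lambda,1]$, and put $\beta_2=\beta(r_2)$. Then $\lambda\le4a_0\beta_2^2$ and $r_2\le CE^{0.85/m}\le\beta_2$.

Rescale $r_2$ to one. Then $P(r)\le\lambda$ and $\beta(r)\le\beta_2r$ for $r\ge1$. Also $S_t\ge0$ at the origin for $t\le2$.

Let $r_0$ maximize $h(r)r^{-1/100}$ on $[r_c,1]$, and put $\mathsf h(r)=h(r_0)(r/r_0)^{1/100}$. Then $r\bar\beta(r)\le C\mathsf h(r)$ on $[r_c,1]$. Since $h(r_0)\le r_0$, we also have $\beta_2\le r_0^{0.99}$.

Let $g_t$ be the heat kernel of $\R^m$ at the origin. Write $p_t=\int g_tp$, and likewise $K_t$. Define $f$ and $V$ with a new cutoff at $|z|\sim1$, and put
\[
H=\int g_tf,\quad\Phi=\frac12\int g_t\,y\cdot V,\quad \Gamma=\frac1{2t}\int g_tG(y,y),\quad I=\int_0^t\Gamma .
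\]
A dot denotes $t\,d/dt$, and $r=\sqrt t$. Test \eqref{e:inner} with $yg_t$. For $t\le2$ we obtain
\begin{equation}\label{e:level}
2\dot p_t=\Gamma-K_t+O(\lambda r),\qquad 2tp_t=I+S+O(\lambda t).
\end{equation}
Next use \eqref{e:outer}, \eqref{e:moment}, \eqref{e:holder}, Theorem \ref{t:decay} and the observation on tails. All the bounds involved grow at most polynomially with $|y|/r$, so they can be integrated against $g_t$. For $r\ge r_c$ we find
\begin{equation}\label{e:Hdot}
H\le C\mathsf h^2,\qquad|\Phi-tK_t|\le Ct(\beta_2^3+\lambda),\qquad|\dot H-2\Phi|\le C\mathsf h^2(\mathsf h/r)^{1/2}.
\end{equation}
Lemma \ref{l:sheet}(3) and \eqref{e:holder} give
\begin{equation}\label{e:Hlow}
H(2)\ge c\beta_2^2,\qquad H(2r_0^2)\ge c\,h(r_0)^2 .
\end{equation}

\smallskip
\noindent\textbf{Claim.} $I(t)\le Ca\,\mathsf h(\sqrt t)^2$ for $r_0^2\le t\le2$.

\smallskip
Put $\mathsf e=\mathsf h^2(\mathsf h/r)^{1/2}+\lambda t$. By \eqref{e:cs},
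\[
\dot I\ge2\Phi^2/H\ge2a\Phi-a^2H/2 .
\]
By \eqref{e:level} and \eqref{e:Hdot}, both $2\Phi$ and $\dot H$ equal $2(I+S-\dot S)+O(\mathsf e)$. Since $S\ge0$, the function $\mathcal J=I+aS-aH/2$ satisfies
\[
\dot{\mathcal J}\ge a(I+S)-a^2H/2-Ca\mathsf e\ge a\mathcal J-Ca\mathsf e .
\]
The first part of $\mathsf e$ decays like a power of $t$. So if the claim failed at some time, with a large constant, we would get $\mathcal J(2)\ge-Ca\lambda$. Then \eqref{e:level} would give $aH(2)\le C\lambda\le C\ep_1a\beta_2^2$. For small $\ep_1$ this contradicts \eqref{e:Hlow}. The claim is proved.

\smallskip
It follows that $\beta(r_0)\ge\delta_1$. Indeed, fix $\tau$ so that the upper bound for $H(\tau^2r_0^2)$ is less than half the lower bound for $H(2r_0^2)$. If $\beta(r_0)<\delta_1\ll\tau\delta_2$, then $\tau r_0\ge r_c$. Integrating \eqref{e:Hdot} between these times and using $\Phi^2\le H\dot I$, we get $c\le C_\tau(\sqrt a+\sqrt{\delta_1})$, which is false.

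By the observation on smooth cores we must also have $r_0\le\lambda_1^{1/2m}$, as otherwise $P\le\lambda_1^{1/2}$ at all radii at least $r_0$. In particular $\beta_2\to0$ as $E\to0$.

\subsection{The Core at a Thick Point}
Now rescale $r_0$ to one, so that $\lambda_1^{-1/2m}\le r_2\le1/E$. We know that
\[
I(t)\le Ca\,t^{1/100}\quad(1\le t\le r_2^2),\qquad P(\rho)\le C\rho^{-1}+C\lambda_1\quad(\rho\ge1).
\]
By \eqref{e:Hdot} and $\Phi^2\le H\dot I$, the integral of $\tr\sG$ on each fixed cylinder tends to zero with $E$. So the core is smooth, and $\lambda_*=a+\sup_{\rho\ge1}P(\rho)$ tends to zero. Put
\[
R=\lambda_*^{-1/4n},\qquad P_*=\sup_{\rho\ge R}P(\rho).
\]

The excess of $\sC_R^*$ is at most $C\lambda_*R^m$. By stationarity, the horizontal gradient of $|F|^2$, smoothed at a fixed small scale, is $O((\lambda_*R^m)^{1/2})$ there. Comparing with the central slice and using (K1), we get $r_A\ge c$ on $\sC_R^*$. Interior estimates then give $R^2|w|\le1$.

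Let $\chi_R$ cut off at $|z|\sim R$. Since $\delta_A^*\delta_A\ge0$, \eqref{e:weitz} gives
\[
\Delta_y\int\chi_R^2|w|^2dz\ge-CR^{-2}\int\chi_R^2|w|^2dz-CR^{-2}P_* .
\]
By the mean value inequality and the observation on tails, $p\le CP_*$ on $B_{2R}$. Hence $\lambda_2<\sM p(0)\le CP_*$.

Next use $-\Delta|u|\le C\xi$ on $\sC_{r_2}$. Take the $L^2$ norm over a slice $y\in B_R$. The part of the Newtonian potential coming from distances of order $\rho$ has norm at most $C\fint_{B_{2\rho}(y)}p$. For $\rho\le1$ it has norm at most $C\rho^2P_*$. Summing over $\rho$, and treating heights larger than $r_2/2$ as tails, we obtain
\begin{equation}\label{e:Wcore}
W\le CP_*^2\log^2(R/P_*)+\lambda_1^{1/2}=o(P_*)\qquad\text{on }B_R .
\end{equation}

Put $t_1=R^2/M$ with $M$ large. Then $S(t_1)/t_1\le(o(1)+Ce^{-cM})P_*$. The first identity in \eqref{e:level} gives
\[
P_*\le C\sup_{t\ge t_1}p_t\le Cp_{t_1}+Cat_1^{-0.99}+C\lambda_1 .
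\]
The second identity bounds $p_{t_1}$ by $Cat_1^{-0.99}+S(t_1)/t_1+C\lambda_1$. Hence $P_*\le Ca/R$. Therefore $\lambda_*\le Ca$, so $R\ge ca^{-1/4n}$, and
\begin{equation}\label{e:thick}
\sM p(0)\le Ca^{1+1/4n}.
\end{equation}

\subsection{Proof of Theorem \ref{t:signed}}
At thick points with $U=0$ we have \eqref{e:thick}. By \eqref{e:Wcore} we also have
\[
W\le C(\sM p)^2\log^2(L/\sM p)+\lambda_1^{1/2}.
\]
For $t\ge\lambda_2$ the weak type inequality gives $|\{\sM p>t\}|\le Ct^{-1}\int_{\{\sM p>\sqrt E\}}p$. So these points contribute at most
\[
C\big(a^{1+1/4n}\log^2L+\lambda_1^{1/4}\big)\int_{\{\sM p>\sqrt E\}}p .
\]
If $\gamma$ is small, the coefficient is at most $CL^{-1-\gamma}$. Together with \eqref{e:hopf} and \eqref{e:thin}, this proves the theorem. \qed

\section{Curved Sheets}\label{s:curved}

Let $\Sigma$ be as in Section \ref{s:neck}, with mean curvature $\vec H$. Let $\ell$ and $h$ be small positive functions on $\Sigma$, each varying by a bounded factor on the balls $B^*_{\ell(y)}(y)$. Put $L=|\log h|$. We assume
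\begin{equation}\label{e:hyp}
h\le C\ell^J,\qquad\ell L^3\le1,\qquad\ell|\nabla h|\le Ch,\qquad|\vec H|\le Ch .
\end{equation}
We also assume that $A$ is a sheet of height $Ch$ over $\Sigma$ satisfying \eqref{e:rough}.

Let $\pi$ be the nearest point projection and $z=x-\pi(x)$. Let $\chi$ cut off at $d\sim\sqrt h$. From now on $[g]$ is the density of $\pi_*(\chi g\,dx)$ on $\Sigma$. Define $p,G,K,f,V,W$ by \eqref{e:dens}, and define the center of mass $\bar z=[z|F|^2]$. Inequality \eqref{e:cs} still holds. For a test object $\varphi$ put
\[
\|\varphi\|(y)=\sup_{B^*_\ell(y)}\sum_{j\le3}\ell^j|\nabla^j\varphi| .
\]

\begin{theorem}\label{t:curved}
If $J$ is large, then on each ball $B_\ell$, and for $h\le\rho\le\ell$,
\begin{equation}\label{e:avg}
\fint_{B_\ell}p\le C\frac{h^2}{\ell^2},\qquad\fint_{B_\ell}p\le C\fint_{B_\ell^*}K+Ch^2,\qquad\fint_{B_\rho}[|z|^2|F|^2]\le Ch^2 .
\end{equation}
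Moreover, for compactly supported $\varphi\ge0$ and $Y$,
\begin{align}
\Big|\int\varphi K+V\cdot\nabla\varphi\Big|&\le C\int\|\varphi\|Lh^2,\label{e:G1}\\
\Big|\int f\dv Y+2V\cdot Y\Big|&\le C\int\|Y\|h^2,\label{e:G2}\\
\Big|\int p\dv Y-G:\nabla Y-\langle\nabla_Y\vec H,\bar z\rangle\Big|&\le C\int\|\nabla Y\|h^2+\|Y\|(p+L^2h^2),\label{e:G3}\\
\int\varphi W&\le C\int\|\varphi\|(L^{-1-\gamma}p+h^2).\label{e:G4}
\end{align}
\end{theorem}

We also need two facts at and below the scale $\ell$. Let $\zeta$ be a normal field with $|\zeta|+|\nabla\zeta|\le Ch$. Let $f^\zeta_\rho(y)$ be the average of $[|z-\zeta|^2|F|^2]$ against a fixed radial bump function scaled to $B_\rho(y)$.

\begin{theorem}\label{t:local}
\begin{enumerate}
\item For $h\le\rho\le\ell$, with $\mathsf e=(h/\rho)^{1/2}+\rho^c$,
\[
|\rho\,\partial_\rho f^\zeta_\rho|\le C\rho h\Big(\fint_{B_\rho}p\Big)^{1/2}+Ch^2\mathsf e,\qquad\rho\,\partial_\rho f^0_\rho\ge-Ch^2\mathsf e .
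\]
\item Suppose $\Sigma$ is minimal and $\ell,h$ are constant. Then over $B_\ell$ there is a minimal graph $\Sigma'$ within $Ch$ of $\Sigma$ whose center of mass satisfies
\begin{equation}\label{e:centered}
\Big|\int\langle\bar z,\varphi\rangle\Big|\le C\int\|\varphi\|\,\ell^2h .
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{t:curved}}
Let $P_\rho$ denote the supremum of the averages of $p$ on balls of radius $\rho$ in the region under discussion.

\emph{Step 1.} On a ball of radius $\sqrt h$, the connection is a sheet of height $Ch$ over a tangent plane of $\Sigma$. By Theorem \ref{t:decay} we have $d^2|F|\le C(h/d)^{3/2}$ for $d\le h^{3/4}$. Likewise, cylinders of radius $\rho\le h^{3/4}$ have scale invariant excess at most $C(h/\rho)^{3/2}$.

For larger $d$ use \eqref{e:Fneck} with $r=h^{3/4}$ and $\sP\le Ch^{3/8}$. We obtain the last bound in \eqref{e:avg}, and $P_\rho\le C(h/\rho)^{3/2}$ for $\rho\le h^{3/4}$.

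\emph{Step 2.} Put $r_0=h^{1-c_0}$, where $c_0\ll\gamma$. Cover $\Sigma$ by balls of radius $r_0$, and on each use the tangent plane at its center. The flat and curved splittings differ by an angle $O(r_0)$. So $w$ changes by $O(r_0|F|)$, $u$ changes by $O(r_0|w|+r_0^2|F|)$, and the projections differ by $O(r_0^2)$. Replacing $W$ by its flat version therefore costs $C(r_0p+r_0^3)$ on average.

Apply Theorem \ref{t:signed} with $E$ equal to $r_0^2$ plus the rescaled flat excess. Then $E\le C(\fint p+r_0^2)\le Ch^{c_0}$. We estimate the three terms of that theorem.

The set $\{\sM p>\sqrt E\}$ has relative measure at most $C\sqrt E$, so the flat excess on it is at most $C\fint p+CE^{3/2}$. Next, $E^{1+\gamma}\le Ch^c\fint p+Ch^2$ by the choice of $c_0$. Finally, the tilt contributes at most $Cr_0^2(h/r_0)^3\le Ch^2$ to $E_1$. The rest of $E_1$ is at most $Ch^c\fint p$ plus a multiple of the excess at heights larger than $h^{1-c_0/2}$.

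That last excess also bounds the part of $W$ above height $r_0$. By \eqref{e:wneck} its average on $B_\rho$ is at most $Ch^cP_\rho+Ch^2$. Define $\|\varphi\|_{r_0}$ as $\|\varphi\|$ with $r_0$ in place of $\ell$. For $\varphi\ge0$ supported in $B_\rho$, with $h^{0.9}\le\rho\le\ell$, we conclude that
\begin{equation}\label{e:locsign}
\int\varphi W\le CL^{-1-\gamma}\int\|\varphi\|_{r_0}\,p+C\rho^m\sup\|\varphi\|_{r_0}\,(h^cP_\rho+h^2).
\end{equation}
Take $\varphi$ to be a high power of a cutoff function, so that $\|\varphi\|_{r_0}\le C\varphi+h^3$. This gives
\begin{equation}\label{e:pKcurved}
\fint_{B_{\rho/2}}p\le C\fint_{B_\rho}K+Ch^cP_\rho+Ch^2 .
\end{equation}

\emph{Step 3.} Let $\mathrm{II}_z$ be the shape operator. The gradient of $z$ is the identity on normal vectors and $-\mathrm{II}_z(I-\mathrm{II}_z)^{-1}$ on horizontal vectors. So testing $T$ with $\chi\varphi z$ gives \eqref{e:outer} with the additional errors
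\[
\varphi\,O\big((h|z|+|z|^2)|F|^2+|z|\xi\big),\qquad|\nabla\varphi|\,O(|z|^2|w||F|).
\]
By \eqref{e:wneck} and \eqref{e:Fneck}, the error from $\nabla\chi$ has average at most $CL(hP_\rho+h^2)$. With \eqref{e:cs} we get $\fint_{B_\rho}K\le Ch^2\rho^{-2}+Ch^cP_\rho$.

Insert this in \eqref{e:pKcurved}. The gain $h^c$ is a power of $h$, so finitely many iterations on larger balls give
\[
P_\rho\le Ch^2\rho^{-2}\qquad(h^{0.9}\le\rho\le\ell).
\]
Theorem \ref{t:neck}(2) now gives
\begin{equation}\label{e:point}
|F|\le Ch^2d^{-4}+C|\log d|\quad(d\ge h^{3/4}),\qquad|w|\le C\quad(d\sim\sqrt h).
\end{equation}
By \eqref{e:holder}, the average of $[|z|^2|w||F|]$ on $B_\rho$ is at most $Ch^2((h/\rho)^{1/2}+h^c)$.

Fix $J$ so large that all terms of size $h^{2+c}\ell^{-C}$ which occur are at most $h^2$. Then \eqref{e:avg}, \eqref{e:G1} and \eqref{e:G4} follow.

\emph{Step 4.} Lift $Y$ to $\bar Y=(I-\mathrm{II}_z)Y$, as in \cite{OA1}. The gradient of $\bar Y$ has no vertical block. Its symmetrized mixed block is $O(|z||Y|)$. Its horizontal block is $\nabla Y+O(|z|(|Y|+|\nabla Y|))$. By the Codazzi equation, the trace of this block is
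\[
\dv Y-\langle\nabla_Y\vec H,z\rangle+O(|z|^2|Y|).
\]
Testing $T$ with $\chi|z|^2\bar Y$ gives \eqref{e:G2}.

For \eqref{e:G3} we use a second cutoff $\chi'$ at $d\sim s=h^{2/3}$. Test $T$ with $\chi'\bar Y$ and subtract $\int Q\wedge d(\chi'\pi^*\iota_Y\mathrm{vol}_\Sigma)=0$. The Jacobian of $\pi$ is $1+O(h|z|+|z|^2)$. Apart from terms of size $h^{2+c}\ell^{-C}|Y|$, the errors are
\[
|\nabla Y|\,O\big((h|z|+|z|^2)|F|^2+|z|\xi\big),\qquad|Y|\,O(|z||w||F|),\qquad|Y|\,O(|\nabla\chi'|\xi).
\]
The first two are bounded as in \eqref{e:G3}. By \eqref{e:wneck}, the average of the third is at most
\[
C|Y|s^3\big((h^2P_\ell+L^2h^4)s^{-6}+1\big)\le C|Y|(P_\ell+L^2h^2).
\]
This is the reason for the choice of $s$. By \eqref{e:wneck} and \eqref{e:point}, changing $\chi'$ back to $\chi$ changes $p$, $G$ and $\bar z$ by $O(h^2)$ on average. This proves \eqref{e:G3}. \qed

\subsection{Proof of Theorem \ref{t:local}}
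For a radial bump $\varphi_\rho$ we have $\rho\partial_\rho\varphi_\rho=-\dv(y\varphi_\rho)$ up to curvature terms. Also $y\varphi_\rho=-\rho^2\nabla\Psi_\rho$, where $\Psi_\rho\ge0$ is another bump. Test $T$ with $\chi|z-\zeta|^2\bar Y$ for $Y=y\varphi_\rho$. The main term is $2\int\varphi_\rho\,y\cdot[T(z-\zeta,\cdot)]$, which is bounded by the Cauchy-Schwarz inequality. When $\zeta=0$, Step 3 shows that it equals $2\rho^2\int\Psi_\rho K\ge0$ up to an error $Ch^2\mathsf e$. The other errors were bounded on $B_\rho$ in Steps 1 and 3. This proves (1).

For (2), let $\varphi$ be a normal field and test $T$ with $\chi(\varphi-\sum_i\langle z,\nabla_i\varphi\rangle e_i)$. The mixed terms cancel to leading order. The horizontal block gives $-\langle\bar z,\Delta\varphi\rangle$, together with curvature terms of size $[|z||F|^2]+p\le Ch$ on average. The cutoff term is $O(Lh^{3/2})$. Hence
\[
\Big|\int\langle\bar z,\Delta\varphi\rangle\Big|\le C\int\|\varphi\|h .
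\]
By duality with the Schauder estimates, on a smaller ball $\bar z$ differs from a harmonic normal field $v=O(h)$ by a term satisfying \eqref{e:centered}. The graph of $v$ has mean curvature $O(h)$. By the contraction mapping principle it is within $C\ell^2h$ of a minimal graph $\Sigma'$.

The charge condition gives $[|F|^2]=1+O(p+L^2h^2)$. So when $\Sigma$ is replaced by the normal graph of a field $v$ with $\|v\|\le Ch$, the center of mass changes by $-v+O(h^{1+c}\ell^{-C})$, in the weak sense of \eqref{e:centered}. This proves (2). \qed

\section{Linearized Limits}\label{s:linear}

We now study the objects obtained by dropping the errors in Theorem \ref{t:curved}.

\begin{definition}
A \emph{linearized limit} on a ball in $\R^m$ is a collection of Radon measures $f,V,G,p$, with $K=\tr G$, such that
\[
\dv V=K,\quad\nabla f=2V,\quad\nabla p=\dv G,\quad2p\le K\le4p,\quad\begin{pmatrix}f&V\\V&G\end{pmatrix}\ge0 .
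\]
\end{definition}
Since $\Delta f=2K\ge0$, the measure $f$ is a subharmonic function.

\begin{theorem}\label{t:linear}
If $f\not\equiv0$, then $\dim_{\cH}\{f=0\}\le m-1$. In particular $f$ vanishes on no open set.
\end{theorem}

\subsection{The Frequency}
With $\psi=(R^2-|y|^2)_+$, a weight used in \cite{Ku}, put
\begin{equation}\label{e:freq}
\begin{gathered}
H=\int\psi^{10}f,\quad D=\int\psi^{11}p,\quad N=\frac D{11H},\quad\tilde N=\frac1H\int\psi^{10}V\cdot y,\\
\mathcal V=\frac1H\int\psi^{10}G(y,y)-\tilde N^2\ge0 .
\end{gathered}
\end{equation}
Test the three equations with $\psi^{11}$, $y\psi^{10}$ and $y\psi^{11}$. We get
\begin{gather*}
\int\psi^{11}K=22\tilde NH,\qquad RH'=(m+20+2\tilde N)H,\\
RD'=(m+22)D-\int\psi^{11}K+22(\tilde N^2+\mathcal V)H .
\end{gather*}
Hence $N\le\tilde N\le2N$ and
\begin{equation}\label{e:Nprime}
RN'=2(\tilde N-N)(\tilde N-1)+2\mathcal V .
\end{equation}

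\subsection{Proof of Theorem \ref{t:linear}}
By \eqref{e:Nprime}, $\max(N,1)$ is nondecreasing. So $H$ satisfies a doubling inequality at every center, and $f$ vanishes on no open set. The same formula shows that $(N-1)HR^{-m-22}$ is nondecreasing.

Suppose $\cH^s(\{f=0\})>0$ for some $s>m-1$. We have $|\nabla f|^2\le2f\Delta f$, also after mollification, so $\sigma=\sqrt f$ is subharmonic. At $\cH^s$-almost every point, $\Delta\sigma(B_r)\le Cr^s$ for small $r$. At such a zero,
\[
\sup_{B_r}\sigma\le Cr^{s-m+2}=o(r).
\]
Then $HR^{-m-22}\to0$, and so $N\ge1$ for all $R$. Thus the closed set $Z$ of centers at which $N\ge1$ for all $R$ has positive $\cH^s$ measure.

At points of $Z$ the frequency is monotone. By doubling, normalized rescalings converge to a nonzero linearized limit with $N$ equal to a constant $N_0\ge1$. By \eqref{e:Nprime} this limit has $\tilde N=N_0$ and $\mathcal V=0$. Then $V\cdot y=N_0f$, so $f$ is homogeneous of degree $2N_0$.

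Now apply Federer's reduction \cite{Fe}. The condition defining $Z$ passes to limits. Blowing up at a density point of $Z$ for $\cH^s_\infty$ therefore preserves $\cH^s(Z)>0$. As $s>m-1$, we can choose this point outside any proper subspace. Each further blow up adds a direction of invariance for $f$. We arrive at a nonzero constant which is homogeneous of positive degree, a contradiction. \qed

\section{The Center Manifold}\label{s:center}

Fix a small dimensional slope bound, so that minimal graphs satisfying it obey interior estimates. Define
\[
\bh(x,r)=\inf\ \sup\{|z-v(y)|:(y,z)\in\cK\cap B_r(x)\}.
\]
The infimum is over all $m$-planes, and all minimal graphs $v$ with this slope bound over the projection of $B_r(x)$. This quantity is monotone under inclusion of balls.

For $x\in\cK$ let $\ell_x$ be the supremum of the radii $r\le1$ with $\bh(x,r)\ge r^J$.

\begin{theorem}\label{t:center}
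Let $\ep$ be small. Suppose $A$ is a sheet of height $\ep$ over $\R^m$ in $B_1^*$, that $0\in\cK$, and that $\bh(0,r)\le\ep r^J$ for $r\ge r_*$. Then over $B_1$ there are $\Sigma$, $\ell$ and $h\approx\ell^J$ which satisfy the assumptions of Section \ref{s:curved} and the following.
\begin{enumerate}
\item $\ell(y)\le C\ep^{1/J}\max(|y|,r_*)$.
\item $\ell^j|\nabla^j\vec H|\le Ch$ for $j\le4$, and \eqref{e:centered} holds. Hence the term $\langle\nabla_Y\vec H,\bar z\rangle$ may be dropped from \eqref{e:G3}.
\item Each $y$ lies within $C\ell_x$ of the projection of some $x\in\cK$, called a \emph{source}, such that $\ell(y)\le2\ell_x$ and $\ell\le2\ell_x$ at that projection. Every ball $B'$ of radius $\ell_x$ within a fixed multiple of $\ell_x$ from a source satisfies $\fint_{B'}f\ge c\,\ell_x^{2J}$.
\end{enumerate}
\end{theorem}

\subsection{Construction}
For $x\in\cK$ and dyadic $r>\ell_x$, choose a minimal graph $S(x,r)$ within $\min(2r^J,2\ep)$ of $\cK\cap B_r(x)$. Argue by induction from large scales. By Lemma \ref{l:sheet}(1), each point of $S(x,r)\cap B_{r/2}(x)$ is within $C\min(r^J,\ep)$ of $\cK$. So this graph is equally close to $S(x,r/2)$, and to the graphs of comparable scale at nearby centers. Elliptic estimates give closeness in scale invariant $C^{10}$ norms.

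Summing over scales, we see that all these graphs have small $C^{10}$ norm over $\R^m$, and that $A$ is a sheet over each of them. Since $A$ is smooth, Lemma \ref{l:sheet}(1) bounds $\ell_x$ from below.

For a small fixed $\delta'$ put
\[
\ell(y)=\sup_{x\in\cK}\big(\ell_x-\delta'|y-y(x)|\big).
\]
This is positive, because points of $\cK$ lie near every point of every $S(x,r)$. Monotonicity of $\bh$ gives $\ell_x\le C\ep^{1/J}\max(|x|,r_*)$, and (1) follows. A point $x$ at which the expression in the supremum is at least $\ell(y)/2$ is a source for $y$. Let $h$ be a smooth function comparable to $\ell^J$.

Take a cover by balls of radius $\ell$ with bounded overlap. Over each choose a graph $S(x,C\ell)$, and glue these graphs with a partition of unity. Theorem \ref{t:rough}, applied to the result, gives \eqref{e:rough}. This then holds for every graph within $Ch$ of it.

Now replace each local graph by the one given in Theorem \ref{t:local}(2). Two neighboring replacements both satisfy \eqref{e:centered}, so their difference is weakly $O(\ell^2h)$. The difference solves a linear elliptic system, so it is $O(\ell^{2-j}h)$ in $C^j$. Gluing these graphs gives $\Sigma$, and (2) follows.

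Solving a Dirichlet problem gives a minimal graph within $Cr^2\sup|\vec H|$ of $\Sigma$ over $B_{2r}$. Therefore
\begin{equation}\label{e:hbound}
\bh(x,r)\le C\sup_{\cK\cap B_r(x)}d+Cr^2\sup_{B_{2r}}h\le C\sup_{B_{2r}}h .
\end{equation}

\subsection{Blow Ups}
\begin{lemma}\label{l:blow}
Consider a sequence of such center manifolds, with radii $r_j\to0$ and numbers $h_j>0$ such that $r_j\log^2h_j\to0$. Suppose that on balls $B^*_{r_j}$ we have $\ell\le r_j$ and $\fint(f+h^2)\le Ch_j^2$. Rescale the base by $r_j$. Then a subsequence of
\[
h_j^{-2}\big(f,\ r_jV,\ r_j^2G,\ r_j^2p\big)
\]
converges to a linearized limit, and $\bar z/h_j\to0$ weakly.
\end{lemma}
\begin{proof}
The bounds on $K$, $V$ and $p$ follow from \eqref{e:G1}, \eqref{e:cs} and \eqref{e:avg}. We have $L^2h^2\le Ch^2\log^2h_j+h_j^4$. So after normalization all the errors in \eqref{e:G1}--\eqref{e:G4} and \eqref{e:centered} tend to zero.
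\end{proof}

\subsection{Proof of Theorem \ref{t:center}(3)}
Suppose the lower bound fails along a sequence with $\ep\to0$. Apply Lemma \ref{l:blow} around the sources, at the scale $\ell_x$, with $h_j=\ell_x^J$. Its hypotheses hold on balls of radius $M\ell_x$ for every large $M$, because $\ell$ is $\delta'$-Lipschitz. We obtain a linearized limit on $\R^m$ in which $f$ vanishes on a ball. By Theorem \ref{t:linear}, $f$ vanishes identically in the limit.

We claim that $d=o(h_j)$ on $\cK\cap B_{\ell_x}(x)$. Suppose instead that this set has a point with $d\ge\tau h_j$. Apply Lemma \ref{l:sheet}(3) over the tangent plane, on the ball of radius $h_j^{3/4}$. It gives $f^0_\rho\ge c(\tau)h_j^2$ at $\rho=Mh_j$ for each large fixed $M$, with $c(\tau)$ independent of $M$. By Theorem \ref{t:local}(1), half of this bound persists up to $\rho=c\ell_x$. This contradicts the vanishing of the limit.

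Now \eqref{e:hbound} gives $\bh(x,\ell_x)=o(\ell_x^J)$, contrary to the definition of $\ell_x$. \qed

\section{The Frequency Bound}

In the setting of Theorem \ref{t:center}, define the quantities \eqref{e:freq} on $\Sigma$. Here $|y|$ is the geodesic distance to the point of $\Sigma$ nearest the origin, and the vector $y$ is $|y|\nabla|y|$. Put $\mathcal L=|\log H|$ and $\mathcal N=\max(N,1,R\mathcal L)$.

\begin{theorem}\label{t:freq}
There is $R_*>0$ such that for $r_*\le R\le R'\le R_*$,
\[
\mathcal N(R)\le C\mathcal N(R'),\qquad RH'(R)\le C\mathcal N(R)H(R).
\]
\end{theorem}

\begin{proof}
Put $H_j=\int\psi^{10+j}f$. Let $\hat\psi=\psi+R\ell$ on $\{|y|\le R+C\ell\}$, and $\hat\psi=0$ elsewhere, so that $\|\psi^j\|\le C\hat\psi^j$. We first show that
\begin{equation}\label{e:dom}
\int\hat\psi^{10+j}h^2\le CH_j\qquad(j=-1,0,1).
\end{equation}
By Theorem \ref{t:center}(1), a source of a point in the support of $\hat\psi$ has $\ell_x\ll R$. Attach to it a ball $B'$ of radius $\ell_x$, within $C\ell_x$ of it, which lies at least $\ell_x$ inside $B_R$. Choose a disjoint Vitali subfamily of these balls. Every point of the support lies within $C\ell_x$ of a chosen ball $B'$ with $h\le C\ell_x^J$ and $\hat\psi\le C\inf_{B'}\psi$ at that point. Now Theorem \ref{t:center}(3) gives \eqref{e:dom}.

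In particular $H\ge c\,\ell^Ch^2$ on the support of $\hat\psi$, so $L\ge c\mathcal L$ there. Conversely $L\le C\mathcal L$ except where $h\le H^2$, and that set contributes negligibly. Put $\mathsf e=\mathcal LH_1/H+R^2\le CR^2\mathcal L$.

Repeat the computation of Section \ref{s:linear}, using \eqref{e:G1}--\eqref{e:G4} and $\nabla y=I+O(R^2)$. First,
\[
RH'=(m+20+2\tilde N+O(R))H .
\]
Since $RH'=20R^2H_{-1}$, we get $R^2H_{-1}\le C(1+|\tilde N|)H$. In the layer where $\psi\le R\ell$ use $\fint_{B_\ell}p\le Ch^2\ell^{-2}$. With \eqref{e:dom} this gives
\[
\int\hat\psi^{11}p\le CD+CR^2H_{-1}\le C(N+|\tilde N|+1)H .
\]
Next, \eqref{e:G1} and \eqref{e:G4} give
\[
N-C\mathcal L^{-1-\gamma}(N+|\tilde N|+1)-C\mathsf e\le\tilde N\le2N+C\mathsf e .
\]
This proves the second assertion.

Suppose now that $N\ge C_0\max(1,R\mathcal L)$ with $C_0$ large. Then $N/2\le\tilde N\le3N$. By \eqref{e:G3}, formula \eqref{e:Nprime} holds with an error $C(RN+N\mathsf e)$. Hence
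\begin{equation}\label{e:Nerr}
RN'\ge2\mathcal V-C\mathcal L^{-1-\gamma}N^2-CRN-CN\mathsf e .
\end{equation}

To absorb the last term, test \eqref{e:G2} with $y\psi^{11}$. This gives $\int\psi^{11}V\cdot y\le CR^2H$. By \eqref{e:cs} we have $\int\psi^{10}(V\cdot y-\tilde Nf)^2/f\le\mathcal VH$. Therefore $\tilde NH_1\le CR^2H+R(H_1\mathcal VH)^{1/2}$, and so
\[
H_1\le CR^2H\,(N^{-1}+\mathcal VN^{-2}).
\]
Thus $N\mathsf e\le CRN+CR\mathcal V$.

Put $s=-\log R$, so that $d\mathcal L/ds=RH'/H\ge N$. For small $R$, \eqref{e:Nerr} becomes
\[
\frac d{ds}\log N\le C\mathcal L^{-1-\gamma}\frac{d\mathcal L}{ds}+CR .
\]
In all cases $d\mathcal L/ds\ge0$ and $d(R\mathcal L)/ds\le CR\mathcal N$. So the same differential inequality holds almost everywhere for $\max(N,C_0,C_0R\mathcal L)$. Its right side has bounded integral, because $\gamma>0$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

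We return to a limit $(A,\nu)$ of smooth connections $A_i$. Points with $\Theta=0$ are regular by (K1). Suppose that $Z=\Sing(A,\nu)\cap\{\Theta<2\}$ has positive $\cH^s$ measure for some $s\in(m-1,m)$.

\subsection{Choice of a Point}
Apply the density theorem for $\cH^s_\infty$ to the sets $Z\cap\{\Theta\ge t\}$ with $t$ rational. We find a point of $Z$, which we take as the origin, and dyadic radii $r_j\to0$ such that
\begin{equation}\label{e:fat}
\cH^s_\infty\big(Z\cap B_{r_j}\cap\{\Theta\ge\Theta(0)-1/j\}\big)\ge c\,r_j^s .
\end{equation}
A tangent measure along $r_j$ has maximal density on a set of dimension larger than $m-1$. By (K2) it is a multiple of an $m$-plane. By (K3) and (K4), $\Theta(0)=1$. Monotonicity then gives $\theta\le1+\ep_0$ on all balls near the origin, for large $i$.

Pass to a subsequence so that $\bh_{A_i}(0,r)$ converges for every dyadic $r$, and call the limit $\bh(r)$.

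We have $\bh(r)>0$ for every $r$. Otherwise the cores converge into a smooth minimal graph $S$. Theorem \ref{t:rough} then shows that $F_A$ is bounded near the origin. So $A$ is stationary, and it extends smoothly by (K5). Then $\nu$ is a stationary varifold supported in $S$, and so is a constant multiple of its area measure. The origin would be regular.

Apply the same argument to a tangent measure along radii $s_j\to0$. If $\bh(s_j)/s_j\to0$, the tangent measure is a regular cone, hence a plane. The converse is clear. By a diagonal argument, the tangent measure is also a plane if $\bh(\tau s_j)\le C\tau^2s_j$ for each fixed dyadic $\tau\le1$ and all large $j$.

\subsection{Choice of Scales}
Let $\Lambda_j$ be the maximum of $\bh(r)r^{-J}$ over dyadic $r$ between $r_j$ and a fixed small radius.

If $\Lambda_j$ is bounded, choose a fixed small unit of length $\rho$, and a fixed radius $R_j$ much smaller than $\rho$.

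If $\Lambda_j\to\infty$, let $R_j\to0$ be a maximizing radius. Along a subsequence, either $R_j/r_j$ is bounded or the criterion above applies. In both cases the tangent measure along $R_j$ is a plane, so $\bh(R_j)/R_j\to0$. Choose the unit $\rho_j$ by $\Lambda_j\rho_j^{J-1}=c\,\ep$. Then $\rho_j\to0$ and $R_j/\rho_j\to0$.

In both cases the criterion shows that $\mu$ is as close as we wish to a plane at the unit scale. In these units $r_j\to0$ and
\[
\bh(r)\le C^{-1}\ep\,r^J\quad(r_j\le r\le C),\qquad\bh(R_j)\ge c\,R_j^J,
\]
with $c>0$ independent of $j$.

Choose $i=i(j)$ so large that $A_i$ satisfies these inequalities up to a factor two, and that $r_{A_i}\le r_j^j$ on $Z\cap B_{r_j}$. After a translation by at most $2r_j^j$ we have $0\in\cK$. By Lemma \ref{l:charge}, Theorem \ref{t:center} applies with $r_*=r_j$.

Let $M$ be a large fixed constant and put $R'=MR_j\le R_*$. By \eqref{e:hbound}, $\ell\ge cR_j$ somewhere in $B_{4R_j}$. So \eqref{e:dom} gives $H(R')\ge cR_j^{m+20+2J}$. By \eqref{e:G1} and \eqref{e:avg}, $D(R')\le CR_j^{m+20+2J}$. Hence $\mathcal N(R')\le C$.

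By Theorem \ref{t:freq}, $RH'\le CH$ on $[r_j,R']$. Put $h_j^2=r_j^{-m-20}H(r_j)$. Then
\[
r_j^C\le h_j\le Cr_j^J,\qquad\fint_{B_{Mr_j/2}}(f+h^2)\le Ch_j^2 .
\]
Lemma \ref{l:blow} gives a linearized limit with $f_\infty\not\equiv0$.

\subsection{A Uniform Height Bound}
We claim that $h\le Ch_j$ on $B_{Mr_j/4}$. Let $\mathsf h(\rho)=\sup_{B_\rho}h$, and let $t$ be a small fixed multiple of $r_j$. Consider a source $x$ of a point of $B_\rho$.

If $\ell_x\ge ct$, then Theorem \ref{t:center}(3) gives $\ell_x^J\le C_th_j$ directly. Otherwise test \eqref{e:G1} and \eqref{e:G2} with radial bumps centered at the source, as in Theorem \ref{t:local}(1). The averages of $f$ are then nondecreasing between the radii $\ell_x$ and $t/2$, up to a total error $Cr_j\mathsf h(\rho+t)^2$. In either case
\[
\mathsf h(\rho)^2\le C_th_j^2+Cr_j\,\mathsf h(\rho+t)^2 .
\]
Since $h_j\ge r_j^C$, a bounded number of iterations proves the claim.

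We may therefore apply Section \ref{s:curved} near the origin with the constant functions $\ell=r_j$ and $h=Ch_j$. By \eqref{e:point} and \eqref{e:rough}, the resulting change of cutoff does not affect the limits of $f/h_j^2$ and $\bar z/h_j$. We use the new cutoff from now on.

\subsection{Persistence of Singular Points}
We have $\fint_{B_{2r_j}}p\le Ch_j^2r_j^{-2}$. Fix a large $\Lambda$. By a Vitali covering and \eqref{e:fat}, there is a set $Z_j\subset Z\cap B_{r_j}$ with $\cH^s_\infty(Z_j)\ge cr_j^s$ such that, around the projection of each of its points,
\begin{equation}\label{e:morrey}
\fint_{B_\rho}p\le\Lambda\frac{h_j^2}{r_j^2}\Big(\frac{r_j}\rho\Big)^{m-s}\qquad(h_j\le\rho\le r_j).
\end{equation}
The rescaled sets converge, along a subsequence, to a compact set $Z_\infty\subset\R^m$ with $\cH^s_\infty(Z_\infty)>0$.

Let $x_j\in Z_j$ converge to $y\in Z_\infty$. Let $\zeta_j$ be a normal field extending the normal coordinate of $x_j$, with $|\zeta_j|+|\nabla\zeta_j|\le Ch_j$. Rescale at $x_j$ by $h_j$. By \eqref{e:morrey} the excess tends to zero on bounded sets. Also $r_{A_i}(x_j)/h_j\to0$. By Lemma \ref{l:product}, the energy converges to the plane through $x_j$. Hence $f^{\zeta_j}_{M'h_j}=o(h_j^2)$ for each fixed $M'$.

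Integrate Theorem \ref{t:local}(1) from $M'h_j$ to $\tau r_j$, using \eqref{e:morrey} and $m-s<1$. We obtain
\[
h_j^{-2}f^{\zeta_j}_{\tau r_j}\le C\tau^{1/2}+C(M')^{-1/2}+o(1).
\]
Since $\bar z/h_j\to0$ weakly, the left side converges to the average of $f_\infty+|\lim\zeta_j/h_j|^2$ at the scale $\tau$ around $y$. Let $M'\to\infty$ and then $\tau\to0$. It follows that $f_\infty(y)=0$.

Thus $f_\infty$ vanishes on a set of positive $\cH^s$ measure, with $s>m-1$, but does not vanish identically. This contradicts Theorem \ref{t:linear}, and Theorem \ref{t:main} is proved. \qed

\subsection{Proof of Corollary \ref{c:sphere}}
Pull the connections back to $\R^{n+1}\setminus\{0\}$. They are stationary on $\R^{n+1}$. By monotonicity, the density of their limit at any point is at most its density at infinity. That density is the limiting energy divided by $\operatorname{Vol}(S^{n-4})$, which is less than two. By Theorem \ref{t:main}, the cone over $\Sing(A,\nu)$ has dimension at most $n-4$. \qed

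\end{document}
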